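\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\cost}{\mathrm{cost}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\spn}{\mathrm{span}}

\begin{document}

\title{Cost of groups, trees and the cost versus $L^{2}$ Betti number problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the cost of every countably infinite group is one plus its first
$L^{2}$ Betti number. This answers a question of Gaboriau.

As consequences, having cost $1$ is a quasi-isometry invariant of finitely
generated groups, and for groups with fixed price the rank gradient of every
Farber chain is the first $L^{2}$ Betti number.
\end{abstract}

\section{Introduction}

Let $\Gamma$ be a countably infinite group, acting essentially freely by measure
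preserving maps on a standard probability space $(X,\mu)$. The \emph{cost} of
the action is the infimum of the edge measures of the Borel graphs on $X$ whose
components are the orbits \cite{levitt,gabcost}. The cost of the group,
$\cost(\Gamma)$, is the infimum of the costs of all such actions. The group has
\emph{fixed price} if all of them have the same cost.

Gaboriau \cite{gabihes} proved that $\cost(\Gamma)\geq 1+\beta_{1}^{(2)}(\Gamma)$,
where $\beta_{1}^{(2)}$ is the first $L^{2}$ Betti number, and asked about the
converse.

\medskip

\noindent\textbf{Cost vs $L^{2}$ Betti number problem.} \emph{Is
$\cost(\Gamma)=1+\beta_{1}^{(2)}(\Gamma)$ for every countably infinite group
$\Gamma$?}

\medskip

We show that the answer is yes.

\begin{theorem}
\label{groups}For every countably infinite group $\Gamma$ we have
\begin{equation*}
\cost(\Gamma)=1+\beta_{1}^{(2)}(\Gamma)
\end{equation*}
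and this cost is attained by an ergodic essentially free action.
\end{theorem}

The equality was known for treeable groups \cite{gabcost,gabihes,cgmt} and for
several families of groups of cost $1$. These include groups with an infinite
amenable normal subgroup \cite{gabcost}, higher rank lattices \cite{fmw,slutsky}
and products of two infinite groups \cite{khezeli}. The cost has also been
computed for one-relator groups \cite{pw} and for free Burnside groups of large
odd exponent \cite{burnside}. The closest predecessor of Theorem \ref{groups} is
the theorem of Hutchcroft and Pete \cite{hp} that infinite Kazhdan groups have
cost $1$.

Gaboriau's inequality holds for each action separately, and he asked about
equality at that level too. There the answer is negative: a recent preprint of
OpenAI \cite{openai} gives a group of cost $1$ whose Bernoulli shift has cost
greater than $1$. In that example the cost drops when a finite `height'
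coordinate is added to the space. Our second theorem says that the gap can
always be closed by adding randomness. An \emph{extension} of an equivalence
relation is one that factors onto it bijectively on classes; see Section
\ref{basics}.

\begin{theorem}
\label{relations}Let $R$ be a countable probability measure preserving
equivalence relation with infinite classes. Then $R$ has an extension $R'$ with
\begin{equation*}
\cost(R')=1+\beta_{1}^{(2)}(R).
\end{equation*}
\end{theorem}

Ab\'{e}rt and Nikolov \cite{abnik} identified the \emph{rank gradient}
\begin{equation*}
\mathrm{RG}(\Gamma,(\Gamma_{n}))=\lim_{n\rightarrow\infty}
\frac{d(\Gamma_{n})-1}{\left|\Gamma:\Gamma_{n}\right|}
\end{equation*}
of a Farber chain with the cost of the action on the boundary of its coset tree,
minus one. Here $d$ is the minimal number of generators. They pointed out that
equality for all actions would force the rank and the first Betti number of
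$\Gamma_{n}$ to grow at the same rate. Theorem \ref{groups} shows that failure of
fixed price is the only possible obstruction to this.

\begin{corollary}
\label{gradient}Let $\Gamma$ be an infinite finitely generated group. Then
$\Gamma$ has fixed price if and only if its Bernoulli shift has cost
$1+\beta_{1}^{(2)}(\Gamma)$. In this case every Farber chain $(\Gamma_{n})$ has
rank gradient $\beta_{1}^{(2)}(\Gamma)$. If moreover $\Gamma$ is finitely
presented, then $d(\Gamma_{n})-\beta_{1}(\Gamma_{n})=o(\left|\Gamma:\Gamma_{n}\right|)$.
\end{corollary}

The theorem also makes cost $1$ a geometric property.

\begin{corollary}
\label{qi}Among infinite finitely generated groups, having cost $1$ is invariant
under quasi-isometry.
\end{corollary}

Let us describe the proof. Start with any generating graph. We show that one can
save at least one eighth of the amount by which its edge measure exceeds
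$1+\beta_{1}^{(2)}$. To do so we cut the graph into single edges and glue it back
together in finitely many random rounds. Each piece, or \emph{cell}, is kept in
the form of a tree, by paying for the contraction of some sets of vertices.

In a round, each cell is selected with probability $\delta$, and the selected
cells are glued to each other. From the point of view of one cell, the others
merely identify some of its vertices. So the new cycles can be studied inside a
single tree, where Gaussian height functions allow us to turn $L^{2}$ statements
into combinatorial ones. If the identifications have dimension $g(\delta)$, then
we can restore the tree structure at a price of $g(\delta)-g(\delta/2)$, while the
dimension of the trees drops by $g(\delta)$. It remains to choose $\delta$ so that
either $g(\delta/2)\geq g(\delta)/8$ or $g(\delta)$ is negligible, and this is
possible by pigeonhole.

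Selecting whole infinite clusters at random, and iterating, is an idea of
Hutchcroft and Pete \cite{hp}. Lowering cost by a height function occurs in
\cite{openai}, and is similar in spirit to spatial coupling in coding theory
\cite{kru}. Our use of random orders and sprinkling follows the theory of
minimal spanning forests \cite{lps}. The trees come from the structure theory of
Dicks and Dunwoody \cite{dd}.

\medskip

Section \ref{basics} sets up graphs, their dimension and a relative version of
cost. In Section \ref{heights} we prove that cost equals dimension for quotients
of trees. In Section \ref{cuts} we show that such a quotient is again a tree, up
to a small error. Section \ref{gluing} contains the gluing argument. The results
stated above are deduced in Section \ref{applications}.

\section{Graphs, dimension and cost \label{basics}}

In this section we define the relative cost and the $L^{2}$ rank of a family of
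identifications in a graph, and state the result comparing them.

Let $R$ be a countable measure preserving Borel equivalence relation on a
standard probability space $(X,\mu)$. All objects are Borel and null sets are
discarded. An \emph{extension} of $R$ is a relation $R'$ of the same kind on
$(X',\mu')$, with a measure preserving map $X'\rightarrow X$ that sends each
$R'$-class bijectively onto an $R$-class. Countably many extensions have a common
one, their relatively independent product over $X$. We build extensions by
decorating each class at random, with a law that does not depend on a base point
in the class. Then $X'$ consists of the pairs formed by a point and a decoration
of its class. By \emph{labels} we always mean independent uniform labels in
$[0,1]$, independent of everything chosen before.

A \emph{set over $X$} is a standard Borel space $L$ with a countable-to-one map
to $X$. It carries the measure obtained by integrating the counting measures of
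the fibers. We write $|L|$ for the total measure and $L[x]$ for the part lying
over the class of $x$. These measures satisfy the mass transport principle. Sets
over $X$ pull back to extensions without change of measure, and we keep their
names.

A \emph{graph} $G$ consists of the following.

\begin{itemize}
\item A set $V$ over $X$ with an equivalence relation, each class of which lies
in some $V[x]$. These classes are the \emph{vertices}.

\item A set $E$ over $X$ with $|E|<\infty$, the \emph{edges}, and two maps
$E\rightarrow V$ sending $E[x]$ to $V[x]$, which give the ends of an edge.
\end{itemize}

Loops, multiple edges and infinite degrees are allowed. Paths may use edges in
either direction. For $A\subseteq E$ let $G[A]$ be the graph with the same
vertices and edge set $A$.

A \emph{link} of $G$ is a pair of vertices in the same component. A \emph{family
of links} is a set $L$ over $X$, of any measure, with two maps to $V$ as above
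that assign a link to each element. The \emph{quotient} $G/L$ is obtained by
identifying the two ends of each link in $L$. It has the same edges and the same
components as $G$. We say that $F$ \emph{collapses} $L$ if every link of $L$ has
equal ends in $G/F$. Let
\begin{equation*}
c_{G}(L)=\inf|F|
\end{equation*}
where $F$ runs over the families of links of $G$ that collapse $L$, in all
extensions. This number does not change if we first pass to an extension. Also,
\begin{equation}
c_{G}(L_{1}\cup L_{2}\cup\ldots)\leq\sum_{i}c_{G/(L_{1}\cup\ldots\cup L_{i-1})}(L_{i}).
\label{subadd}
\end{equation}

An \emph{invariant subspace} of $\ell^{2}(E)$ is a measurable field $\mathcal{V}$
of closed subspaces of the spaces $\ell^{2}(E[x])$ that depends only on the class
of $x$. Its dimension is
\begin{equation*}
\dim\mathcal{V}=\int_{E}\langle P_{\mathcal{V}}1_{e},1_{e}\rangle\,de
\end{equation*}
where $P_{\mathcal{V}}$ is the orthogonal projection. Sums and spans are always
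closed. We use the standard properties of this dimension \cite{gabihes,luckbook}.
It is additive, it is continuous along increasing unions, and it satisfies the
rank-nullity formula. The span of a family of vectors indexed by $L$ has
dimension at most $|L|$, with equality if the vectors are nonzero and pairwise
orthogonal. The quantity
\begin{equation*}
\rk(\mathcal{U}\mid\mathcal{V})=\dim(\mathcal{U}+\mathcal{V})-\dim\mathcal{V}
\end{equation*}
increases with $\mathcal{U}$ and decreases with $\mathcal{V}$.

A finite walk in $G$ defines a vector in $\ell^{2}(E)$, by counting edges with
signs. Let $Z(G)$ be the span of the closed walks, and put
\begin{equation*}
b(G)=|E|-\dim Z(G).
\end{equation*}
For each link $l$ choose a path $\pi(l)$ joining its ends. Then
$Z(G/L)=Z(G)+\spn\,\pi(L)$. The \emph{rank} of $L$ is
\begin{equation*}
r_{G}(L)=b(G)-b(G/L)=\rk(\spn\,\pi(L)\mid Z(G)).
\end{equation*}
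We may regard edges as links, and then $r_{G}(E)=b(G)$. If $F$ collapses $L$, then
$r_{G}(L)\leq r_{G}(F)\leq|F|$. Hence $r_{G}(L)\leq c_{G}(L)$. Our main technical
result is the converse.

\begin{theorem}
\label{main}For every graph $G$ and every family of links $L$ we have
$c_{G}(L)=r_{G}(L)$.
\end{theorem}

The proof will be completed in Section \ref{gluing}. We need three lemmas on
dimension.

\begin{lemma}
\label{tietze}Graphs with the same vertices and the same components have the same
$b$, and hence the same $r$.
\end{lemma}

\noindent\textbf{Proof.} It suffices to consider a graph $G'$ obtained from $G$ by
adding a family $F$ of links as new edges. Then $Z(G')$ is spanned by $Z(G)$ and the
vectors $1_{f}-\pi(f)$ with $f\in F$, so $\dim Z(G')\leq\dim Z(G)+|F|$. The
projection of $Z(G')$ to $\ell^{2}(F)$ has dense image and kills $Z(G)$, so equality
holds. $\square$

\begin{lemma}
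\label{continuity}For every graph $G$ and $\varepsilon>0$ there is $\eta>0$ such
that, in any extension, $|E\setminus A|<\eta$ implies $b(G[A])<b(G)+\varepsilon$.
\end{lemma}

\noindent\textbf{Proof.} Choose a family of closed walks, of finite measure and
bounded length, whose span has codimension less than $\varepsilon/2$ in $Z(G)$. The
number of these walks through an edge is an integrable function on $E$. So if
$\eta$ is small, the walks that meet $E\setminus A$ have measure less than
$\varepsilon/2$. The others lie in $Z(G[A])$. $\square$

\begin{lemma}
\label{greedy}Let $\mathcal{V}$ be an invariant subspace, let $(\xi_{l})_{l\in L}$
be a family of vectors with $|L|<\infty$, and let
$d=\rk(\spn\{\xi_{l}\}\mid\mathcal{V})$. Give $L$ labels $\lambda$ and put
\begin{equation*}
\mathcal{V}_{p}=\mathcal{V}+\spn\{\xi_{l}\mid\lambda(l)<p\},\qquad
N_{p}=\{l\in L\mid\xi_{l}\notin\mathcal{V}_{p}\}.
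\end{equation*}
Then
\begin{equation*}
\int_{0}^{1}\frac{|N_{p}|}{1-p}\,dp=d\qquad\text{and}\qquad|N_{p}|\leq\frac{d}{p}.
\end{equation*}
The set $B=\{l\mid\xi_{l}\notin\mathcal{V}_{\lambda(l)}\}$ has measure $d$. Its
vectors are linearly independent, and together with $\mathcal{V}$ they span
$\mathcal{V}_{1}$.
\end{lemma}

\noindent\textbf{Proof.} Let $q(p)$ be the measure of those $l$ for which $\xi_{l}$
is not in the span of $\mathcal{V}$ and the $\xi_{m}$ with $m\neq l$ and
$\lambda(m)<p$. This condition does not involve the label of $l$. So
$|N_{p}|=(1-p)q(p)$ and $|B|=\int q$. The function $q$ is non-increasing.

For $l\in B$, take the component of $\xi_{l}$ orthogonal to
$\mathcal{V}_{\lambda(l)}$. These vectors are nonzero, pairwise orthogonal and lie
in $\mathcal{V}_{1}\ominus\mathcal{V}$. Hence $|B|\leq d$, and the vectors of $B$ are
linearly independent.

Now let $B_{n}=\{l\mid\xi_{l}\notin\mathcal{V}_{\lfloor n\lambda(l)\rfloor/n}\}$. This
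set contains $B$, and its measure is a Riemann sum of $q$, so
$|B_{n}\setminus B|\leq|L|/n$. By induction on $i$, the vectors of $B_{n}$ together
with $\mathcal{V}$ span a space containing $\mathcal{V}_{i/n}$. Letting
$n\rightarrow\infty$ we see that $B$ and $\mathcal{V}$ span $\mathcal{V}_{1}$, and so
$|B|\geq d$. Finally $p\,q(p)\leq\int q=d$. $\square$

\section{Heights on trees \label{heights}}

In this section we prove Theorem \ref{main} for quotients of tree-like graphs.

A \emph{skeleton} of a graph $G$ is a family $T$ of links, of finite measure, with
the following properties.

\begin{itemize}
\item $T$ is a forest on the vertices of $G$, with the same components as $G$.

\item Every link of $T$ lies on the $T$-path of only finitely many edges of $G$.
\end{itemize}

Here the $T$-path of an edge is the path in $T$ between its ends. We call $G$
\emph{treed} if it has a skeleton.

The \emph{boundary} of a set $U$ of vertices is the set of edges with exactly one
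end in $U$. If it is finite, we write $dU$ for its signed indicator vector, which
is orthogonal to all closed walks. Two vertices are \emph{inseparable} if no set
with finite boundary contains exactly one of them.

Trees of infinite degree have infinite balls. The following lemma allows us to
treat these balls as if they were finite.

\begin{lemma}
\label{shortcut}Let $D$ be a countable rooted tree of finite depth and let $\sim$
be an equivalence relation on its vertices. Assume that every union of
$\sim$-classes that contains $u$ but not $v$ has infinite boundary. Open each edge
of $D$ independently with probability $p>0$. Then almost surely $u$ and $v$ are
equivalent under the relation $\sim_{p}$ generated by $\sim$ and the open edges.
\end{lemma}

\noindent\textbf{Proof.} Let $D_{w}$ consist of $w$ and its descendants. Give the
vertex set the topology generated by the sets $D_{w}$ and their complements. It is
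compact and metrizable, because the depth is finite. A clopen set is a finite
Boolean combination of sets $D_{w}$, so it has finite boundary. If
$z_{n}\rightarrow w$, then each edge lies on only finitely many of the paths from $w$
to $z_{n}$.

Couple all values of $p$ by labels. The countably many functions
$p\mapsto\mathbb{P}(w\sim_{p}w')$ are monotone. Decreasing $p$, we may assume that
they are all continuous at $p$. We claim that then $\sim_{p}$ is almost surely a
closed relation.

Suppose that $z_{n}\sim_{p}z_{n}'$, where $z_{n}\rightarrow w$ and
$z_{n}'\rightarrow w'$. Let $F_{n}$ be the union of the edge sets of the paths from
$w$ to $z_{n}$ and from $w'$ to $z_{n}'$. These sets have bounded size, and along a
subsequence they are disjoint. Given the configuration at $p$, for every $p'>p$ one
of them is almost surely open at $p'$, and then $w\sim_{p'}w'$. By continuity at
$p$, it follows that $w\sim_{p}w'$ almost surely on the event that such sequences
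exist. The claim holds.

So the quotient by $\sim_{p}$ is a countable compact Hausdorff space. Distinct
points of such a space are separated by a clopen set. If $u$ and $v$ had distinct
images, the preimage of this set would contradict the assumption. $\square$

\bigskip

For the rest of this section, $G$ is a graph with skeleton $T$, and $G_{0}$ is a
quotient of $G$. For a real function $f$ on the vertices of $G$ let $T_{s}(f)$ be the
set of links of $T$ with $f\leq s$ at both ends. Let $E_{s}(f)$ be the set of edges
with $f\leq s$ at all vertices of their $T$-path. Distances are measured in $T$.

\begin{lemma}
\label{move}Let $u,v$ be vertices of $G$ in the same component, and let $f,f'$ be
functions on this component with $f\leq f'+1$ outside a bounded set. Let $S$ contain
each link of $T$ independently with probability $p>0$. If $u$ and $v$ are
inseparable in $G_{0}[E_{s}(f')]$, then almost surely they coincide in
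$G_{0}/(T_{s+1}(f)\cup S)$.
\end{lemma}

\noindent\textbf{Proof.} Choose a ball $D$ in $T$ that contains $u$, $v$ and all
neighbours of the bounded set. Every link of $T_{s}(f')$ in this component lies in
$D$ or in $T_{s+1}(f)$. Call two vertices equivalent if they coincide in
$G_{0}/T_{s+1}(f)$.

By Lemma \ref{shortcut}, it is enough to rule out a union $U$ of equivalence
classes that contains $u$ but not $v$ and is left by only finitely many links of
$D$. Such a $U$ would be left by only finitely many links of $T_{s}(f')$. Each edge
of $E_{s}(f')$ in the boundary of $U$ has one of these links on its $T$-path. So
there would be only finitely many such edges, contrary to the assumption.
$\square$

\bigskip

For $0<\theta<1$ the kernel $\theta^{\mathrm{dist}(u,v)}$ on a tree is positive
definite \cite{haagerup}. Let $h$ be the centered Gaussian field on the vertices of
$G$ with this covariance, independent on different components. This defines an
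extension. We write $E_{s}=E_{s}(h)$ and $T_{s}=T_{s}(h)$, and $\Phi$ for the standard
normal distribution function. From now on, $o(1)$ denotes a quantity that tends to
$0$ as $\theta\rightarrow1$ with all other data fixed.

For a fixed finite set of vertices in one component, the probability that $h-s$
changes sign on it is $o(1)$. By dominated convergence, in any family of such sets
of finite measure, the sign changes only on a subfamily of measure $o(1)$. For
example,
\begin{equation}
|T_{s}|\leq\Phi(s)|T|\qquad\text{and}\qquad|E\setminus E_{s}|=(1-\Phi(s))|E|+o(1).
\label{sizes}
\end{equation}
Similarly, in any family of closed walks of $G_{0}$ of finite measure, all but
measure $o(1)$ lie inside $E_{s}$ or inside its complement. Such families span
subspaces of arbitrarily small codimension in $Z(G_{0})$. Hence
\begin{equation}
\dim Z(G_{0})=\dim Z(G_{0}[E_{s}])+\dim Z(G_{0}[E\setminus E_{s}])+o(1).
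\label{split}
\end{equation}

We shall also condition the field at one vertex $u$. Let $I$ be a bounded interval
and let $\xi$ be an independent standard normal variable conditioned to lie in $I$.
On the component of $u$ put
\begin{equation*}
h^{u,I}=h+(\xi-h(u))\,\theta^{\mathrm{dist}(u,\cdot)}.
\end{equation*}
Since $h-h(u)\theta^{\mathrm{dist}(u,\cdot)}$ is independent of $h(u)$, the field
$h^{u,I}$ has the law of $h$ conditioned on $h(u)\in I$. The probability of this
condition does not depend on $\theta$. So an event of probability $o(1)$ for $h$ has
probability $o(1)$ for $h^{u,I}$, and the same holds after integrating over a family
of vertices $u$. On the other hand, $|h-h^{u,I}|\leq1$ outside a bounded set, so Lemma
\ref{move} applies to these two fields in either order.

\begin{proposition}
\label{treecost}Let $G_{0}$ be a quotient of a treed graph. Then
$c_{G_{0}}(L)=r_{G_{0}}(L)$ for every family of links $L$.
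\end{proposition}

\noindent\textbf{Proof.} By (\ref{subadd}) and the continuity of dimension we may
assume that $|L|<\infty$. Lemma \ref{greedy} gives $B\subseteq L$ with
$|B|=r_{G_{0}}(L)$ and $\pi(L)\subseteq Z(G_{0}/B)$. Replacing $G_{0}$ by $G_{0}/B$, we
may therefore assume that $\pi(L)\subseteq Z(G_{0})$. We have to show that
$c_{G_{0}}(L)=0$.

Fix $\varepsilon>0$ and a level $s$ with $\Phi(s+1)<\varepsilon$. Let $L_{s}$ be the set
of $l\in L$ whose path $\pi(l)$ lies in $E_{s}$. The vectors $\pi(L_{s})$ and the space
$Z(G_{0}[E_{s}])$ lie in $Z(G_{0})$ and are orthogonal to
$Z(G_{0}[E\setminus E_{s}])$. So (\ref{split}) gives
\begin{equation*}
\rk(\spn\,\pi(L_{s})\mid Z(G_{0}[E_{s}]))=o(1).
\end{equation*}

Give $L$ labels and let $K$ be the set of links with label below $\varepsilon$. By
Lemma \ref{greedy}, all $l\in L_{s}$ outside a set of measure $o(1)$ satisfy
\begin{equation*}
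\pi(l)\in Z(G_{0}[E_{s}])+\spn\,\pi(K\cap L_{s}).
\end{equation*}
The ends of such an $l$ are inseparable in $(G_{0}/K)[E_{s}]$. Indeed, if a set $U$
has finite boundary in that graph, then $dU$ is orthogonal to the right hand side,
and so to $\pi(l)$.

For $l\in L$ let $u$ be its first end, and let $h'=h^{u,I}$ with $I=[s-2,s-1]$. With
probability $1-o(1)$ the path $\pi(l)$ lies in $E_{s}(h')$. So, except with a
probability whose integral over $L$ is $o(1)$, the ends of $l$ are inseparable in
$(G_{0}/K)[E_{s}(h')]$. Let $S$ contain each link of $T$ independently with
probability $\varepsilon$. Lemma \ref{move}, applied to the quotient $G_{0}/K$ with
$f=h$ and $f'=h'$, shows that $K\cup T_{s+1}\cup S$ collapses all of $L$ outside a set
of measure $o(1)$. Adding this set and using (\ref{sizes}), we get
\begin{equation*}
c_{G_{0}}(L)\leq\varepsilon|L|+2\varepsilon|T|+o(1).
\end{equation*}
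As $\varepsilon$ was arbitrary, the proposition follows. $\square$

\section{Finite cuts and structure trees \label{cuts}}

A quotient of a treed graph need not be treed. In this section we show that it
becomes treed after deleting few edges and collapsing a family of small rank.

For a graph $H$ let $W(H)$ be the span of the vectors $dU$, where $U$ runs over the
vertex sets with finite boundary. Clearly $\dim W(H)\leq b(H)$. We first use the
heights of Section \ref{heights} to come close to equality.

\begin{lemma}
\label{manycuts}Let $G_{0}$ be a quotient of a treed graph and let $\varepsilon>0$.
For every large enough $s$ and every $\theta$ close enough to $1$ we have
$\dim W(G_{0}[E_{s}])>b(G_{0})-\varepsilon$.
\end{lemma}

\noindent\textbf{Proof.} Let $S$ be a random subset of the skeleton as in Lemma
\ref{move}, with $|S|<\varepsilon/3$. Give the edges labels, and let $E^{p}$ be the set
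of edges with label below $p$. Put
\begin{equation*}
G_{p}=G_{0}/(S\cup E^{p})\qquad\text{and}\qquad N_{p}=\{e\in E\mid1_{e}\notin Z(G_{p})\}
\qquad(0<p<1).
\end{equation*}
By Lemma \ref{greedy},
\begin{equation}
\int_{0}^{1}\frac{|N_{p}|}{1-p}\,dp=b(G_{0}/S)>b(G_{0})-\varepsilon/3.
\label{np}
\end{equation}

Let $M_{p}$ be the set of edges in $E_{s}$ whose ends are not inseparable in
$(G_{0}/E^{p})[E_{s}]$. Write $W=W(G_{0}[E_{s}])$. For $e\in M_{p}$, some vector of $W$
vanishes on $E^{p}$ but not at $e$. So $P_{W}1_{e}$ is not in the span of the vectors
$P_{W}1_{f}$ with $f\in E^{p}$. Lemma \ref{greedy}, applied to the vectors $P_{W}1_{e}$,
gives
\begin{equation}
\int_{0}^{1}\frac{|M_{p}|}{1-p}\,dp\leq\dim W.
\label{mp}
\end{equation}
We claim that for each fixed $p$,
\begin{equation}
|(N_{p}\cap E_{s})\setminus M_{p}|=o(1).
\label{claim}
\end{equation}
The lemma follows from this. Indeed,
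$|N_{p}\setminus E_{s}|\leq(1-p)|E\setminus E_{s}|$ and $|N_{p}|\leq(1-p)|E|$. So by
(\ref{sizes}), (\ref{np}), (\ref{mp}) and dominated convergence,
\begin{equation*}
\dim W\geq b(G_{0})-\varepsilon/3-(1-\Phi(s))|E|-o(1).
\end{equation*}

To prove the claim, let $A=E\setminus E_{s+1}$ and let
\begin{equation*}
\mathcal{U}=Z(G_{p})+\spn\,\pi(T_{s+1}),\qquad F(h)=\{e\in A\mid1_{e}\in\mathcal{U}\}.
\end{equation*}
All links of $T_{s+1}$ outside a set of measure $o(1)$ have their path $\pi$ in
$E_{s+1}$. Together with (\ref{split}) for $G_{p}$, this shows that
\begin{equation*}
\rk(\mathcal{U}\mid Z(G_{p}[A])+\ell^{2}(E_{s+1}))=o(1).
\end{equation*}
Projecting to $\ell^{2}(A)$, we get $\rk(\ell^{2}(F(h))\mid Z(G_{p}[A]))=o(1)$, and so
$\rk(\ell^{2}(F(h))\mid Z(G_{p}))=o(1)$. Computing this rank as a trace, and keeping
only the edges of $F(h)$, yields
\begin{equation*}
\int_{F(h)}\mathrm{dist}(1_{e},Z(G_{p}))^{2}\,de=o(1).
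\end{equation*}
The integrand is positive on $N_{p}$ and depends neither on $h$ nor on $\theta$. Hence
$|F(h)\cap N_{p}|=o(1)$.

Now let $e$ be an edge with first end $u$, and let $h'=h^{u,I}$ with $I=[s+2,s+3]$.
Then $e\notin E_{s+1}(h')$. Suppose that $e\in E_{s}\setminus M_{p}$. Apply Lemma
\ref{move} to the quotient $G_{0}/E^{p}$, with $f=h'$ and $f'=h$. It shows that almost
surely $e$ is a loop in $G_{p}/T_{s+1}(h')$, and so $e\in F(h')$. Thus the left hand
side of (\ref{claim}) is at most the integral over $e$ of the probability that
$e\in F(h')\cap N_{p}$. This is $o(1)$, because $|F(h)\cap N_{p}|=o(1)$. $\square$

\bigskip

Next we turn finite cuts into a skeleton. The first half of the proof is the
uncrossing argument of Dicks and Dunwoody \cite[Chapter II]{dd}. We include it
since we need a Borel version.

\begin{lemma}
\label{structure}Let $H$ be a graph and let $\varepsilon>0$. In some extension there
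is a family of links $L$ such that $H/L$ is treed and $b(H/L)>\dim W(H)-\varepsilon$.
\end{lemma}

\noindent\textbf{Proof.} By a \emph{cut} we mean a partition of a component into two
nonempty \emph{sides} $U$ and $U^{c}$ with finite boundary. Its \emph{size} $\|U\|$ is
the number of boundary edges. Cuts form a set over $X$, and their vectors span
$W(H)$. Two cuts \emph{cross} if all four \emph{corners}, the intersections of
their sides, are nonempty. A cut is \emph{thin} if its vector is not a finite
linear combination of vectors of smaller cuts. Both sides of a thin cut are
connected, as otherwise we could split one side into its components.

Each edge $e$ lies in only finitely many cuts of size at most $k$ with connected
sides \cite{tw}. This is clear if $e$ is a bridge. Otherwise every such cut contains
an edge of a fixed path that joins the ends of $e$ and avoids $e$, so we can delete
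$e$ and use induction on $k$. It follows that any two vertices are separated by only
finitely many thin cuts of size at most $k$. If a thin cut crosses a cut $U$, then
both its sides contain boundary edges of $U$. So $U$ is crossed by only finitely many
thin cuts of size at most $k$.

Let $\mathcal{N}_{0}=\emptyset$. Obtain $\mathcal{N}_{k}$ from $\mathcal{N}_{k-1}$ by
adding a maximal set of thin cuts of size $k$, subject to no two members crossing.
This can be done in a Borel way, because locally finite Borel graphs have Borel
maximal independent sets \cite{kst}. We claim that every cut $U$ of size $k$ is a
linear combination of members of $\mathcal{N}_{k}$.

We use induction on $k$, and then on the number of members crossing $U$. We may
assume that $U$ is thin. If it crosses no member, then it is a member. Otherwise
let it cross $B\in\mathcal{N}_{k}$. The sizes of two opposite corners add up to at
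most $k+\|B\|$. Suppose that both $U$ and $U^{c}$ contain a corner of size greater
than $k$, say $\|U\cap B\|>k$. Then $\|U^{c}\cap B^{c}\|<\|B\|\leq k$, so
$\|U^{c}\cap B\|>k$, and so $\|U\cap B^{c}\|<\|B\|$. Thus $B^{c}$ is the disjoint union
of two smaller cuts, which is impossible as $B$ is thin.

Hence one side of $U$ is the union of two corners of size at most $k$. A cut that
crosses neither $U$ nor $B$ has a side inside a corner, and so it crosses no corner.
Also $B$ crosses no corner. So the two corners cross fewer members than $U$ does,
and the claim follows.

By the claim and Lemma \ref{greedy}, for large $k$ we can find, in an extension, a
linearly independent family $\mathcal{M}\subseteq\mathcal{N}_{k}$ of finite measure
whose span has dimension greater than $\dim W(H)-\varepsilon/2$. Its members do not
cross, and any two vertices are separated by finitely many of them. So each
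component of $H$ has a \emph{structure tree} \cite[Section II.1]{dd}. Its edges are
the members of $\mathcal{M}$ in that component. The component's vertices map to the
nodes of the tree, so that the two sides of a tree edge pull back to the two sides
of the corresponding cut.

Call a node \emph{empty} if no vertex maps to it. An empty node has infinite
degree, since otherwise the vectors of its incident cuts would sum to zero, with
suitable signs. Let $m$ be its distance from the nonempty nodes. Then infinitely
many of its incident edges start a path of length $m$ to a nonempty node. Indeed,
if only finitely many did, all incident edges could send unit mass to these,
contradicting the mass transport principle and $|\mathcal{M}|<\infty$.

Now drop each member of $\mathcal{M}$ independently, with a positive probability so
small that the dropped cuts have measure less than $\varepsilon/2$. Contract the
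corresponding tree edges. Almost surely every empty node is merged with a
nonempty one. Let $L$ consist of the links of $H$ whose ends are not separated by a
remaining cut. The vertices of $H/L$ are then exactly the nodes of the contracted
trees. The edges of these trees form a skeleton of $H/L$, because each of them comes
from a finite cut. The vectors of the remaining cuts are orthogonal to $Z(H/L)$, so
$b(H/L)>\dim W(H)-\varepsilon$. $\square$

\begin{proposition}
\label{retree}Let $G_{0}$ be a quotient of a treed graph, with edge set $E$, and let
$\eta>0$. In some extension there are $A\subseteq E$ and a family $L$ of links of
$G_{0}[A]$ such that $G_{0}[A]/L$ is treed and
\begin{equation*}
|E\setminus A|<\eta,\qquad b(G_{0}[A])<b(G_{0})+\eta,\qquad r_{G_{0}}(L)<\eta.
\end{equation*}
\end{proposition}

\noindent\textbf{Proof.} Let $\varepsilon=\eta/3$ and $A=E_{s}$, where $s$ is large and
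$\theta$ is close to $1$. By (\ref{sizes}) and Lemmas \ref{continuity} and
\ref{manycuts}, we can arrange that $|E\setminus A|<\eta$, that
$b(G_{0}[A])<b(G_{0})+\varepsilon$ and that $\dim W(G_{0}[A])>b(G_{0})-\varepsilon$.
Lemma \ref{structure} gives $L$ such that $G_{0}[A]/L$ is treed and
$b(G_{0}[A]/L)>b(G_{0})-2\varepsilon$. So $L$ has rank less than $3\varepsilon$ in
$G_{0}[A]$. Its rank in $G_{0}$ is not larger, since $Z(G_{0}[A])\subseteq Z(G_{0})$.
$\square$

\section{Gluing trees together \label{gluing}}

In this section we prove Theorem \ref{main}. Let $G$ be an arbitrary graph. Isolated
vertices play no role, so we may take $V$ to be the set of half-edges, two for each
edge. A pair of half-edges at the same vertex of $G$ will be called a \emph{joint}.

A \emph{stage} is a pair $(A,\mathcal{B})$, defined in some extension. Here
$A\subseteq E$, and $\mathcal{B}$ is an equivalence relation on $V$ whose pairs are
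links of $G$. We require that the graph $H$ with vertex set $V/\mathcal{B}$ and edge
set $A$ be treed. We call $H$ the graph of the stage, and its components the
\emph{cells}. We view cells as sets of half-edges.

Every link of $H$ is a link of $G$, and any two half-edges that coincide in $H$ also
coincide in $G/\mathcal{B}$. So for families $K,L$ of links of $H$ we have
\begin{equation}
c_{G/(\mathcal{B}\cup K)}(L)\leq c_{H/K}(L)=r_{H/K}(L)
\label{transfer}
\end{equation}
where the equality is Proposition \ref{treecost}.

The following lemma describes one round of gluing.

\begin{lemma}
\label{round}Let $(A,\mathcal{B})$ be a stage with graph $H$, let $J\geq1$ be an
integer and let $\eta>0$. Then there are a number $g\geq0$ and, in a further
extension, a stage $(A',\mathcal{B}')$ with graph $H'$, such that $A'\subseteq A$,
$\mathcal{B}'\supseteq\mathcal{B}$ and the following hold.

\begin{enumerate}
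\item $|A\setminus A'|<\eta$.

\item $b(H')\leq b(H)-g+\eta$.

\item $c_{G}(\mathcal{B}')\leq c_{G}(\mathcal{B})+\frac{7}{8}g+8^{-J}|E|+\eta$.

\item Conditionally on the old stage, every joint belongs to $\mathcal{B}'$ with
probability at least $4^{-J}$.
\end{enumerate}
\end{lemma}

\noindent\textbf{Proof.} Let $C$ be a cell and let $\mathcal{S}$ be a set of other
cells. We say that $a,a'\in C$ are \emph{connected through} $\mathcal{S}$ if there is a
sequence of half-edges
\begin{equation*}
a=y_{0},\ x_{1},y_{1},\ \ldots,\ x_{k},y_{k},\ x_{k+1}=a'\qquad(k\geq0)
\end{equation*}
such that each $(y_{i},x_{i+1})$ is a joint, and $x_{i},y_{i}$ lie in a common cell
$C_{i}\in\mathcal{S}$ for $1\leq i\leq k$. In a shortest such sequence the cells $C_{i}$
are distinct.

Give the cells labels. For $0<\delta\leq1$ call a cell \emph{selected} if its label is
below $\delta$. Let $L_{\delta}$ consist of the pairs that lie in a selected cell and
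are connected through the other selected cells. These are links of $H$. Put
\begin{equation*}
g(\delta)=r_{H}(L_{\delta})\leq|E|.
\end{equation*}
Either $g(\delta/2)\geq g(\delta)/8$ for some $\delta\in\{1,1/2,\ldots,2^{-J+1}\}$, or
$g(2^{-J})\leq8^{-J}|E|$. In both cases we can fix $\delta\geq2^{-J}$ with
\begin{equation}
g(\delta)-g(\delta/2)\leq\tfrac{7}{8}g(\delta)+8^{-J}|E|.
\label{doubling}
\end{equation}
Let $g=g(\delta)$.

We first claim that
\begin{equation}
c_{G/\mathcal{B}}(L_{\delta})\leq g(\delta)-g(\delta/2).
\label{saving}
\end{equation}
Call a selected cell \emph{early} if its label is below $\delta/2$ and \emph{late}
otherwise. Split $L_{\delta}$ into its parts $L^{1}$ and $L^{2}$ in early and in late
cells. Let $K\subseteq L^{2}$ consist of the pairs in late cells that are connected
through the early cells.

The spaces $Z(H/L)$ are orthogonal sums over the cells, and the summand of a cell
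depends only on the links of $L$ in that cell. Hence
$r_{H}(L^{1})+r_{H}(L^{2})=g(\delta)$. Moreover, inside a given cell, $K$ and
$L_{\delta/2}$ are defined by the same rule from the labels of the other cells. The
only difference is that the cell's own label is required to lie in
$[\delta/2,\delta)$ for $K$ and in $[0,\delta/2)$ for $L_{\delta/2}$. So
$r_{H}(K)=g(\delta/2)$.

Next, $L^{1}$ collapses $K$ in $G$. Indeed, take a shortest sequence connecting a
pair $a,a'$ of $K$ through early cells, and let $C$ be the late cell of this pair. Then
$y_{i}$ and $x_{i}$ are connected through the selected cells
$C_{i+1},\ldots,C_{k},C,C_{1},\ldots,C_{i-1}$. So $(y_{i},x_{i})\in L^{1}$ for each $i$, while
the two half-edges of a joint already coincide in $G$. Using (\ref{subadd}) and
(\ref{transfer}) we get
\begin{equation*}
c_{G/\mathcal{B}}(L_{\delta})\leq r_{H}(L^{1})+r_{H/K}(L^{2})
=r_{H}(L^{1})+r_{H}(L^{2})-r_{H}(K)
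\end{equation*}
which is (\ref{saving}).

Now apply Proposition \ref{retree} to $H_{0}=H/L_{\delta}$. We obtain $A'\subseteq A$ and a
family of links $L^{\ast}$ such that $H^{\ast}=H_{0}[A']/L^{\ast}$ has a skeleton $T'$.
Call a joint \emph{glued} if both its half-edges lie in selected cells. Let
$\mathcal{B}'$ be generated by $\mathcal{B}$, $L_{\delta}$, $L^{\ast}$ and the glued joints.
So $H'$ is obtained from $H^{\ast}$ by identifying along the glued joints.

We check that $T'$ is still a forest in $H'$. A cycle would give a closed sequence of
half-edges with three kinds of steps: distinct links of $T'$, pairs from
$\mathcal{B}\cup L_{\delta}\cup L^{\ast}$, and glued joints. Only the last kind can change
the cell. Let $C$ be a cell containing one of the links of $T'$ in the cycle. Every
excursion from $C$ starts and ends with a glued joint and visits only selected
cells. So its two ends in $C$ form a pair of $L_{\delta}$. The same holds for a glued
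joint with both half-edges in $C$. Replacing these parts by pairs of $L_{\delta}$ gives
a nonempty closed walk along distinct links of $T'$ in $H^{\ast}$, which is
impossible.

So $T'$ is a forest in $H'$. It has the same components as $H'$, and the $T'$-path of
each edge is the same as in $H^{\ast}$. Thus $H'$ is treed, and $(A',\mathcal{B}')$ is a
stage.

Property 1 is part of Proposition \ref{retree}. Identifying vertices only creates
closed walks, so
\begin{equation*}
b(H')\leq b(H_{0}[A'])<b(H_{0})+\eta=b(H)-g+\eta
\end{equation*}
which is property 2. Glued joints cost nothing in $G$, and by (\ref{transfer}) we have
$c_{G/(\mathcal{B}\cup L_{\delta})}(L^{\ast})<\eta$. With (\ref{subadd}), (\ref{doubling}) and
(\ref{saving}) this gives property 3. Finally, each joint is glued with probability
at least $\delta^{2}\geq4^{-J}$. $\square$

\bigskip

About $4^{J}$ rounds glue most joints, while each round loses only $8^{-J}|E|$. This
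leads to the following estimate.

\begin{proposition}
\label{eighth}Let $G$ be a graph and let $L$ be a family of links with $|L|<\infty$.
Then
\begin{equation*}
c_{G}(E)\leq\tfrac{7}{8}|E|+\tfrac{1}{8}b(G)\qquad\text{and}\qquad
c_{G}(L)\leq r_{G}(L)+7(|E|-b(G)).
\end{equation*}
\end{proposition}

\noindent\textbf{Proof.} We may assume that every link of $L$ has distinct ends, and
we represent them by the first and last half-edges of $\pi(l)$. Let $\varepsilon>0$.
Choose a family $Y$ of closed walks, of finite measure, whose span has codimension
less than $\varepsilon$ in $Z(G)$.

A walk in $G$ passes through finitely many edges and joints. Call it \emph{intact}
at a stage $(A,\mathcal{B})$ if these edges lie in $A$ and these joints lie in
$\mathcal{B}$. An intact walk is a walk in the graph of the stage. As in Lemma
\ref{continuity}, there is $0<\eta<\varepsilon$ with the following property. If
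$|E\setminus A|<\eta$, and each joint lies outside $\mathcal{B}$ with conditional
probability less than $\eta$ given $X$, then the walks of $Y\cup\pi(L)$ that are not
intact have measure less than $\varepsilon$.

Choose an integer $k$ with $e^{-k}<\eta$, and then $J$ with $k2^{-J}|E|<\varepsilon$. Let
$n=k4^{J}$. Start from the stage where $A=E$ and $\mathcal{B}$ is equality. Its graph is
a disjoint union of edges, so it is treed and has $b=|E|$. Apply Lemma \ref{round} $n$
times, with $J$ and $\eta/n$. Let $(A,\mathcal{B})$ be the last stage, let $H$ be its graph
and let $\gamma$ be the sum of the $n$ numbers $g$. Then $|E\setminus A|<\eta$ and
\begin{equation}
c_{G}(\mathcal{B})\leq\tfrac{7}{8}\gamma+2\varepsilon,\qquad
b(H)\leq|E|-\gamma+\varepsilon.
\label{totals}
\end{equation}
Each joint lies outside $\mathcal{B}$ with conditional probability at most
$(1-4^{-J})^{n}<\eta$.

Let $Z_{0}$ be the span of the intact walks of $Y$. It is contained in $Z(H)$, and it
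has codimension less than $2\varepsilon$ in $Z(G)$. Hence $b(H)\leq b(G)+2\varepsilon$.
To collapse $E$ we may collapse $\mathcal{B}$, then $E\setminus A$, and then $A$. So
(\ref{transfer}) and (\ref{totals}) give
\begin{equation}
c_{G}(E)\leq\tfrac{7}{8}\gamma+b(H)+3\varepsilon.
\label{total}
\end{equation}
Substituting $\gamma\leq|E|-b(H)+\varepsilon$ we get
\begin{equation*}
c_{G}(E)\leq\tfrac{7}{8}|E|+\tfrac{1}{8}b(H)+4\varepsilon
\leq\tfrac{7}{8}|E|+\tfrac{1}{8}b(G)+5\varepsilon.
\end{equation*}
This proves the first inequality.

For the second, (\ref{totals}) and (\ref{total}) also give
$b(G)\leq c_{G}(E)\leq|E|-\gamma/8+4\varepsilon$. Hence
\begin{equation*}
c_{G}(\mathcal{B})\leq7(|E|-b(G))+30\varepsilon.
\end{equation*}
Let $L_{0}$ consist of the links of $L$ whose path is intact. They are links of $H$,
and
\begin{equation*}
r_{H}(L_{0})\leq\rk(\spn\,\pi(L_{0})\mid Z_{0})\leq r_{G}(L)+2\varepsilon.
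\end{equation*}
Collapsing $\mathcal{B}$, then $L\setminus L_{0}$, and then $L_{0}$ by (\ref{transfer}), we
obtain $c_{G}(L)\leq r_{G}(L)+7(|E|-b(G))+33\varepsilon$. $\square$

\bigskip

\noindent\textbf{Proof of Theorem \ref{main}.} Let $c=c_{G}(E)$ and $\varepsilon>0$. In
some extension, $E$ is collapsed by a family of links $F$ with $|F|<c+\varepsilon$. Let
$G_{1}$ be the graph with the vertices of $G$ and edge set $F$. It has the same
components as $G$. So $c_{G_{1}}=c_{G}$ and $c_{G_{1}}(F)=c$, and by Lemma \ref{tietze} also
$b(G_{1})=b(G)$ and $r_{G_{1}}=r_{G}$.

The first inequality of Proposition \ref{eighth}, applied to $G_{1}$, gives
\begin{equation*}
c\leq\tfrac{7}{8}(c+\varepsilon)+\tfrac{1}{8}b(G).
\end{equation*}
As $\varepsilon$ was arbitrary, $c\leq b(G)$. Thus $|F|-b(G_{1})<\varepsilon$, and the
second inequality gives $c_{G}(L)\leq r_{G}(L)+7\varepsilon$ whenever $|L|<\infty$. So the
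theorem holds for such $L$. An arbitrary family is a countable union of families
of finite measure, and (\ref{subadd}) finishes the proof. $\square$

\section{Cost of groups and applications \label{applications}}

In this section we derive the results of the introduction. We use the following
facts from \cite[Section 3]{gabihes}. Let $R$ have infinite classes. Consider the
field of full simplices on its classes, and exhaust it by uniformly locally
bounded Borel subcomplexes $\Sigma_{1}\subseteq\Sigma_{2}\subseteq\ldots$. Let $d_{ij}$ be
the dimension of the closure of the image of the first reduced $L^{2}$ homology of
$\Sigma_{i}$ in that of $\Sigma_{j}$. This number decreases with $j$ and increases with
$i$, and
\begin{equation*}
\beta_{1}^{(2)}(R)=\lim_{i\rightarrow\infty}\lim_{j\rightarrow\infty}d_{ij}.
\end{equation*}
In particular, $\beta_{1}^{(2)}$ does not change in an extension. We have
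$\cost(R)\geq1+\beta_{1}^{(2)}(R)$. If $R$ is the orbit relation of an essentially free
action of $\Gamma$, then $\beta_{1}^{(2)}(R)=\beta_{1}^{(2)}(\Gamma)$.

\bigskip

\noindent\textbf{Proof of Theorem \ref{relations}.} Let $E_{j}$ be the edge set of
$\Sigma_{j}$, and let $G_{j}$ be the graph with vertex set $X$ and edge set $E_{j}$. Put
$E_{0}=\emptyset$. For $i\leq j$ let
\begin{equation*}
r_{ij}=r_{G_{j}}(E_{i})=\rk(\ell^{2}(E_{i})\mid Z(G_{j})).
\end{equation*}
This decreases with $j$ to a limit $r_{i}$. The kernel of the boundary map on
$\ell^{2}(E_{i})$ has codimension at most $1$, since the vertices have measure $1$. The
boundaries of the $2$-simplices of $\Sigma_{j}$ lie in $Z(G_{j})$. Hence
$r_{ij}\leq1+d_{ij}$, and so $r_{i}\leq1+\beta_{1}^{(2)}(R)$ for all $i$.

Let $\varepsilon>0$. By Theorem \ref{main},
\begin{equation*}
c_{G_{j}/E_{i-1}}(E_{i})=r_{ij}-r_{i-1,j}.
\end{equation*}
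Taking $j$ large, we find in some extension a family $F_{i}$ of pairs of related
points, with $|F_{i}|<r_{i}-r_{i-1}+2^{-i}\varepsilon$, such that $E_{i-1}\cup F_{i}$
connects the ends of every edge of $E_{i}$. In a common extension, the union of the
$F_{i}$ generates the relation and has measure at most
$1+\beta_{1}^{(2)}(R)+\varepsilon$.

Let $R'$ be a common extension of the relations obtained in this way for
$\varepsilon=1,1/2,1/3,\ldots$. Generating graphs pull back to extensions, so
$\cost(R')\leq1+\beta_{1}^{(2)}(R)$. The opposite inequality is Gaboriau's. $\square$

\bigskip

\noindent\textbf{Proof of Theorem \ref{groups}.} Apply Theorem \ref{relations} to the
orbit relation of any essentially free action of $\Gamma$. Since $X'\rightarrow X$ is
bijective on classes, the action lifts to an essentially free measure preserving
action on $X'$ with orbit relation $R'$. Its cost is $1+\beta_{1}^{(2)}(\Gamma)$, and no
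essentially free action has smaller cost.

Take generating graphs of $R'$ whose measures tend to this value. They also
generate on almost every ergodic component. By Fatou's lemma, the costs of the
components have average at most $1+\beta_{1}^{(2)}(\Gamma)$. So some essentially free
ergodic component has exactly this cost. $\square$

\bigskip

\noindent\textbf{Proof of Corollary \ref{gradient}.} Ab\'{e}rt and Weiss \cite{aw}
proved that Bernoulli shifts have the largest cost among the essentially free
actions of $\Gamma$. By Theorem \ref{groups} the smallest cost is
$1+\beta_{1}^{(2)}(\Gamma)$, which gives the first statement. The second follows from
\cite[Theorem 1]{abnik}, as the boundary action of a Farber chain is essentially
free. If $\Gamma$ is finitely presented, then
$\beta_{1}(\Gamma_{n})/\left|\Gamma:\Gamma_{n}\right|$ tends to $\beta_{1}^{(2)}(\Gamma)$ by the
approximation theorem of L\"{u}ck and Farber \cite{luck,farber}. $\square$

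\bigskip

\noindent\textbf{Proof of Corollary \ref{qi}.} By Theorem \ref{groups}, $\Gamma$ has cost
$1$ if and only if $\beta_{1}^{(2)}(\Gamma)=0$. This holds if and only if every harmonic
function of finite energy on a Cayley graph of $\Gamma$ is constant \cite{bv}. The
latter property is a quasi-isometry invariant of graphs of bounded degree
\cite{soardi}. $\square$

\bigskip

\noindent\textbf{Remark 1.} The proof leaves the class of Bernoulli shifts in two
places: the Gaussian heights on infinite trees, and the labels that are constant
on infinite cells. The example in \cite{openai} shows that some randomness of this
kind is necessary. The extensions we build are not profinite, so the theorem
does not by itself produce a chain with rank gradient $\beta_{1}^{(2)}(\Gamma)$.

\bigskip

\noindent\textbf{Remark 2.} The rank $r_{G}$ is submodular. So Theorem \ref{main} shows
that relative cost, minimized over extensions, satisfies
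\begin{equation*}
c_{G}(K\cup L)+c_{G}(K\cap L)\leq c_{G}(K)+c_{G}(L)
\end{equation*}
and $c_{G}(K\cup L)=c_{G}(K)+c_{G/K}(L)$, as the rank function of a matroid does.

\end{document}
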